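\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\I}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\se}{\mathfrak{se}(3)}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\title{Instability by weak vorticity of Kirchhoff stable\\ steady motions of underwater vehicles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
The stability theory of a rigid body in an ideal fluid rests on Kirchhoff's equations, which exclude vorticity. That stability is shown to fail in the three dimensional Euler equations. For a body of any shape but a ball, and almost every distribution of mass, all steady screw motions are Lyapunov unstable, apart from the multiples of countably many. So is every steady translation of a triaxial ellipsoid. The perturbations are arbitrarily small in every space $H^s$, the solutions remain classical, and the velocity of the body changes by a fixed amount. The proof places a train of weak vortices along the future path of the body, by a fixed point argument.
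\end{abstract}

\section*{Introduction}
Let a rigid body occupy a compact set $S\subset\R^3$ with smooth connected boundary and outward normal $n$, and let an ideal fluid of unit density fill the exterior $F$. Either there is no gravity, or the body is neutrally buoyant with coincident centers of mass and buoyancy. For $V=(\Omega,v)\in\se$ put $\zeta_V=\Omega\times x+v$. The bracket of vector fields is $[X,Y]=X\cdot\nabla Y-Y\cdot\nabla X$, and $[V,\xi]$ is defined by $\zeta_{[V,\xi]}=[\zeta_V,\zeta_\xi]$. In a frame fixed in the body, the fluid velocity $u$, the pressure $q$, and the body velocity $V$ satisfy
\begin{gather}
\partial_tu+(u-\zeta_V)\cdot\nabla u+\Omega\times u+\nabla q=0,\quad
\dv u=0,\quad (u-\zeta_V)\cdot n|_{\partial S}=0,\label{euler}\\
\I\dot V\cdot\xi=-\I V\cdot[V,\xi]-\int_{\partial S}q\,\zeta_\xi\cdot n
\qquad(\xi\in\se),\label{newton}
\end{gather}
with $u$ and $q$ vanishing at infinity. The positive definite matrix $\I$ contains the mass, first moments, and inertia tensor of the body. ``Almost every distribution of mass'' refers to these ten parameters.

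Let $\phi_V$ be the decaying harmonic function on $F$ with $\partial_n\phi_V=\zeta_V\cdot n$, and put $u_V=\nabla\phi_V$. Define $\M V\cdot\xi=\I V\cdot\xi+\int_Fu_V\cdot u_\xi$ and $\mu=(\pi,p)=\M V$. The flow $u=u_V$ solves (\ref{euler}) and (\ref{newton}) exactly when $\mu$ solves Kirchhoff's equations \cite[Chapter VI]{Lamb},
\begin{equation}\label{kirchhoff}
\dot\mu=X(\mu)=(\pi\times\Omega+p\times v,\;p\times\Omega),
\qquad X(\mu)\cdot\xi=-\mu\cdot[V,\xi].
\end{equation}
These conserve $H=\frac12\mu\cdot V$ and the Casimirs $|p|$ and $\pi\cdot p$. An equilibrium $\mu_e=\M V_e$ is a \emph{steady motion}: a translation if $\Omega_e=0$, and otherwise a screw motion. It will be called \emph{drifting} if $p_e\cdot v_e\ne0$, and \emph{Kirchhoff stable} if it is Lyapunov stable for~(\ref{kirchhoff}).

Kirchhoff stability has been studied since Lyapunov \cite{Lyapunov}, and for underwater vehicles by Leonard \cite{Leonard}, Leonard and Marsden \cite{LM}, and Holmes, Jenkins and Leonard \cite{HJL}. Patrick, Roberts and Wulff \cite{PRW04} showed that at nongeneric momenta, stability on a symplectic leaf need not extend to nearby leaves. Patrick \cite{Patrick} obtained the extension by KAM theory for pure rotations of an ellipsoid, and \cite{PRW08} obtained it for falling, spinning vehicles. All of these results keep the fluid irrotational. But zero vorticity is itself a highly nongeneric value of the momentum of the particle relabeling symmetry, so the question of \cite{Patrick} recurs: does stability survive when that momentum is perturbed?

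The Cauchy problem with vorticity is locally well posed \cite{WZ}. Vladimirov and Ilin \cite{VI} extended Arnold's energy method to the coupled system, but the isovortical variations of an irrotational flow are irrotational. The force on a body in a given weakly nonuniform stream is calculated in \cite{AHP,GM}. Lecaros and Rosier \cite{LR} control a vehicle in the presence of small vorticity over a fixed time, and Glass, Kolumb\'an and Sueur \cite{GKS} steer planar bodies by acting on an outer boundary. For the Euler equations alone, growth in the energy norm is usually derived from an unstable eigenvalue, as in \cite{LZ}. None of this decides the question.

Call a steady motion \emph{Euler unstable} if there are $\delta>0$ and classical solutions $(V_l,u_l)$ of (\ref{euler}) and (\ref{newton}) on intervals $[0,t_l]$, with smooth initial data and compactly supported vorticity, such that
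\[
V_l(0)\to V_e,\qquad \|u_l(0)-u_{V_e}\|_{H^s(F)}\to0\ \text{ for every }s,\qquad
|V_l(t_l)-V_e|\ge\delta .
\]
Since $V$ is measured in the body, this is instability modulo the whole Euclidean group. A motion that is not Kirchhoff stable is trivially Euler unstable. This article shows that \emph{the Kirchhoff stable steady motions are, as a rule, Euler unstable as well, even those that minimize the energy on their leaf}. Proposition~\ref{criterion} gives a criterion, and Theorems~\ref{general} and~\ref{ellipsoid} in the Summary apply it to arbitrary shapes and to ellipsoids. The method needs drift, and does not decide the pure rotations of~\cite{Patrick}.

The mechanism is as follows. A vortex of strength $\eps$ passed by the body changes $\mu$ by order $\eps$. A train of $c/\eps$ such vortices has $H^s$ norm of order $\eps^{1/2}$, but its total effect can be of order $c$. It is passed in time $c/\eps$, which for small $c$ is less than the time the vortices need to deform themselves. One must show that the effect of one vortex is not zero, although it is exponentially small in the distance from the body. One must also place the vortices in phase with a motion that they themselves determine.

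\section{The impulse formulation}
Vorticity will be described by the impulse density of Kuz'min \cite{Kuzmin} and Oseledets \cite{Oseledets}. For a vector field $a$ with compact support in the open set $F$, let $Pa=a-\nabla\psi$ be its $L^2$ projection to the divergence free fields tangent to $\partial S$. Put $b_\xi=u_\xi-\zeta_\xi$, which is divergence free and tangent to $\partial S$. The same is then true of
\[
Y(V,\xi)=[b_V,b_\xi]+b_{[V,\xi]} .
\]
This is, up to sign, the curvature of the connection defined by potential flow; compare \cite{VKM} for planar bodies with circulation. Since $[\zeta_\xi,\nabla\phi]=\nabla(\zeta_\xi\cdot\nabla\phi)$,
\begin{equation}\label{Y}
Y(V,\xi)=[u_V,u_\xi]+\nabla\Theta(V,\xi),\qquad
\Theta(V,\xi)=\zeta_\xi\cdot\nabla\phi_V-\zeta_V\cdot\nabla\phi_\xi+\phi_{[V,\xi]}.
\end{equation}
The functions $\phi_V$ and $\Theta$ are harmonic and $O(|x|^{-2})$. So $u_V$ and $Y$, and all their derivatives, are $O(|x|^{-3})$.

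\begin{proposition}\label{formulation}
Let $a$ have support in a fixed compact subset of $F$, and let $a$ and $\curl a$ be continuous in $t$ with values in $C^{1,1/4}$. Put $w=Pa$ and $b=b_V+w$, and suppose
\begin{gather}
\partial_ta+b\cdot\nabla a+\textstyle\sum_ia_i\nabla b_i=0,\label{transport}\\
\dot\mu=X(\mu)+f,\qquad
f\cdot\xi=\int_Fa\cdot Y(V,\xi)+\int_Fw\cdot(w\cdot\nabla u_\xi).\label{force}
\end{gather}
Then $V$ and $u=u_V+w$ are a classical solution of (\ref{euler}) and (\ref{newton}), with vorticity $\curl a$.
\end{proposition}

\begin{proof}
Write $u=a+\nabla\varphi$. The operator in (\ref{transport}) is the Lie derivative of one-forms, so applied to $u$ it gives $\nabla(\partial_t\varphi+b\cdot\nabla\varphi)$. Also $\sum u_i\nabla b_i=\frac12\nabla|u|^2+\Omega\times u$. Hence (\ref{euler}) holds with $q=\frac12|u|^2-\partial_t\varphi-b\cdot\nabla\varphi=O(|x|^{-2})$. Pairing (\ref{euler}) with $u_\xi$ gives
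\[
-\int_{\partial S}q\,\zeta_\xi\cdot n=-\int_F(\partial_tu+b\cdot\nabla u+\Omega\times u)\cdot u_\xi .
\]
The terms not containing $w$ are those that turn (\ref{newton}) into (\ref{kirchhoff}), and $\partial_tw$ is orthogonal to $u_\xi$. The term quadratic in $w$ integrates by parts to the last term of (\ref{force}). Since $\nabla u_V$ is symmetric, the remaining terms are
\[
-\int_F(b_V\cdot\nabla w+w\cdot\nabla u_V+\Omega\times w)\cdot u_\xi=\int_Fw\cdot[b_V,u_\xi].
\]
This equals $\int w\cdot Y$, because $Y-[b_V,u_\xi]$ is a gradient. That in turn equals $\int a\cdot Y$, because $Y$ is divergence free and tangent to $\partial S$.
\end{proof}

\section{Scattering of a distant vortex}
Fix a drifting steady motion, and choose the body frame so that
\[
V_e=(\Omega_0e_3,v_0e_3),\qquad \mu_e=(\pi_0e_3,p_0e_3),\qquad v_0>0,\quad p_0\ne0.
\]
If $\Omega_e\ne0$ this is achieved by putting the origin on the screw axis. If $\Omega_e=0$ then $p_e\parallel v_e$, and the origin can be moved to make $\pi_e\parallel p_e$. Let $(\rho,\theta,x_3)$ be cylindrical coordinates.

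\subsection{Modes and their amplitudes}
Let $\cA=-DX(\mu_e)^t$, acting on vectors $\xi=(\xi^\Omega,\xi^v)\in\se$. By (\ref{kirchhoff}), the vector $\nu=\cA\xi-[V_e,\xi]$ satisfies
\begin{equation}\label{adjoint}
\M\nu=(\pi_e\times\xi^\Omega+p_e\times\xi^v,\;p_e\times\xi^\Omega).
\end{equation}
In particular the axial rotation $J=(e_3,0)$ has $\cA J=0$ and $\nu=0$.

For $\psi$ harmonic and decaying near infinity, and $h$ harmonic on $\R^3$, put
\[
\pr\psi h=\int_{|x|=r}(h\,\partial_r\psi-\psi\,\partial_rh),\qquad r\text{ large}.
\]
If $\psi$ is extended to $\R^3$ then $\pr\psi h=\int h\,\Delta\psi$, so $\pr{\zeta_\xi\cdot\nabla\psi}h=-\pr\psi{\zeta_\xi\cdot\nabla h}$. The pairings with harmonic polynomials are the multipole coefficients of $\psi$. Hence $\psi=0$ if it pairs to zero with $e^{k\cdot x}$ for all \emph{null} $k\in\mathbb C^3$, meaning $k\cdot k=0$.

For $m\in\mathbb Z$ and real $\kappa\ne0$, define, with $I_m$ the modified Bessel function,
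\begin{equation}\label{h}
\begin{gathered}
h_{m,\kappa}=I_m(|\kappa|\rho)e^{-im\theta-i\kappa x_3}=\frac1{2\pi}\int_0^{2\pi}e^{-im\tau}e^{k(\tau)\cdot x}\,d\tau,\\
k(\tau)=(|\kappa|\cos\tau,\,|\kappa|\sin\tau,\,-i\kappa).
\end{gathered}
\end{equation}
If $\cA\xi=\lambda\xi$ with $\lambda$ imaginary, define the \emph{amplitude}
\[
\cR(\xi,h)=\pr{\phi_\nu}h+\pr{\phi_{V_e}}{\zeta_\xi\cdot\nabla h}.
\]
Say that $\xi$ \emph{radiates} if $\cR(\xi,h_{m,\kappa})\ne0$ for some $m$ and $\kappa\ne0$ such that $\lambda=i(m\Omega_0+\kappa v_0)$. For such $m$ and $\kappa$ one has $\zeta_{V_e}\cdot\nabla h_{m,\kappa}=-\lambda h_{m,\kappa}$, so (\ref{Y}) gives
\begin{equation}\label{ThetaR}
\pr{\Theta(V_e,\xi)}{h_{m,\kappa}}=-\cR(\xi,h_{m,\kappa}).
\end{equation}

\subsection{The response field}
Let $g_s$ be the flow of $\zeta_{V_e}$, which is the position in space of the steadily moving body. The fluid velocity in space is $U_s=(g_s)_*u_{V_e}$. Let $\cE\subset\se$ be an $\cA$-invariant subspace on which $e^{s\cA}$, $s\in\R$, is bounded. For $y$ far from the axis and $\xi\in\cE$, define
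\[
\Psi_s(y)=y+\int_{-\infty}^sU_r(\Psi_r(y))\,dr,\qquad
Z_\xi=\int_{-\infty}^\infty\Psi_s^*(g_s)_*Y(V_e,e^{s\cA}\xi)\,ds,
\]
where $\Psi^*Y=(D\Psi)^{-1}Y\circ\Psi$. The map $\Psi_s$ is Darwin's drift \cite{Darwin}. If an impulse density starts as $a$ and is carried passively by $\Psi_s$, then the time integral of the linear force in (\ref{force}), paired with $e^{s\cA}\xi$, is $\int a\cdot Z_\xi$.

\begin{proposition}\label{profiles}
Suppose every eigenvector of $\cA$ in the complexification of $\cE$ radiates. Let $R$ be large and let $B$ be the open unit ball about $Re_1$. Then there is a linear map $\mathbf a\colon\cE\to C_c^\infty(B;\R^3)$ such that
\[
\int\mathbf a(\xi)\cdot Z_\eta=\xi\cdot\eta\quad(\eta\in\cE),\qquad
\int\mathbf a(\xi)\cdot\zeta_\eta=0\quad(\eta\in\se).
\]
\end{proposition}

\begin{proof}
As in the theory of exponentially small Melnikov integrals, the estimates are made in a complex domain. Constants in this proof do not depend on $R$.

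\emph{Complex estimates.} Each function $\psi=\phi_\eta$ or $\psi=\Theta(V_e,\eta)$ is, far from $S$, the Newtonian potential of a smooth density supported in a fixed ball. For a large constant $L$, let $\cD_r$ be the set of $y\in\mathbb C^3$ within distance $r$ of some $x+i\sigma e_3$, where $x$ is real, $\rho(x)=R$, and $|\sigma|\le R-L$. This set is invariant under $g_s$. For $y\in\cD_3$ and a source point $x'$,
\[
Q=(y-x')\cdot(y-x')=R^2-\sigma^2+x_3^2+2i\sigma x_3+O(R+|x_3|).
\]
Since $R^2-\sigma^2\ge LR$, it follows that $\operatorname{Re}Q\ge\frac12(LR+x_3^2)$ if $L$ is large. Also $R|x_3|\le C|Q|$: use the real part if $|\sigma|\le R/2$ and the imaginary part otherwise. Thus $(R+|x_3|)(1+|x_3|)\le C|Q|$. So $\psi$ continues holomorphically to $\cD_3$, and
\begin{equation}\label{complex}
|\nabla\psi(y)|\le C(R+|x_3|)^{-1/2}(1+|x_3|)^{-3/2}\le CR^{-1/2}(1+|\operatorname{Re}y_3|)^{-3/2}.
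\end{equation}
By Cauchy's estimates the higher derivatives have the same bound on $\cD_2$.

The bound (\ref{complex}) is integrable along the orbits of $g_s$. So for $R>R_0$, say, the equation for $\Psi_s$ is a contraction on $\cD_1$. Its solution is holomorphic, and $\Psi_s-\mathrm{id}$ and $D\Psi_s-1$ are $O(R^{-1/2})$. By (\ref{Y}),
\begin{equation}\label{born}
Z_\xi=\nabla W_\xi+O(R^{-1})\ \text{ on }\cD_1,\qquad
W_\xi=\int_{-\infty}^\infty\Theta(V_e,e^{s\cA}\xi)\circ g_{-s}\,ds .
\end{equation}
In particular $Z_\xi$ is real analytic on the connected region $\rho>R_0$, and tends to zero as $\rho\to\infty$.

\emph{The map $\xi\mapsto Z_\xi$ is injective.} From $\Psi_{s+t}=g_t\Psi_sg_{-t}$ one obtains $Z_\xi=(g_t)_*Z_{e^{t\cA}\xi}$. So the kernel is $\cA$-invariant, and if it is not zero its complexification contains an eigenvector $\xi$. Take $m$ and $\kappa$ as in the definition of radiation. With $K_m$ the other modified Bessel function, there is the classical expansion, for $\rho>\rho'$,
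\[
\int_{-\infty}^\infty\frac{e^{-i\kappa x_3}\,dx_3}{|x-x'|}
=2e^{-i\kappa x_3'}\sum_{l\in\mathbb Z}K_l(|\kappa|\rho)I_l(|\kappa|\rho')e^{il(\theta-\theta')}.
\]
Together with (\ref{ThetaR}), it shows that the coefficient of $e^{im\theta}$ in $\partial_3W_\xi$ at $\rho=R$ is
\[
\frac{i\kappa}{2\pi v_0}\,K_m(|\kappa|R)\,e^{i\kappa x_3}\,\cR(\xi,h_{m,\kappa}).
\]
Since $Z_\xi=0$, by (\ref{born}) this is $O(R^{-1})$ throughout the strip $|\operatorname{Im}x_3|\le R-L$. On one edge of the strip $|e^{i\kappa x_3}|=e^{|\kappa|(R-L)}$, while $K_m(x)\sim\sqrt{\pi/2x}\,e^{-x}$. Hence $\cR(\xi,h_{m,\kappa})=O(R^{-1/2})$ as $R\to\infty$, and $\xi$ does not radiate, a contradiction.

Finally, if $Z_\xi=\zeta_\eta$ on $B$, then this holds for all $\rho>R_0$, so $\eta=0$ by the decay of $Z_\xi$, and then $\xi=0$. Thus bases of $\cE$ and $\se$ give linearly independent functionals $\int a\cdot Z_\xi$ and $\int a\cdot\zeta_\eta$ on $C_c^\infty(B;\R^3)$, and $\mathbf a$ exists.
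\end{proof}

\section{Instability}
\begin{proposition}\label{criterion}
Let $\mu_e$ be a drifting, Kirchhoff stable steady motion. Suppose either that
\begin{enumerate}
\item[(a)] $J$ radiates; or that
\item[(b)] the restriction of $H$ to the symplectic leaf has positive definite Hessian at $\mu_e$, and every eigenvector of $\cA$ with nonzero eigenvalue radiates.
\end{enumerate}
Then there are $\delta,c>0$ such that, for all small $\eps>0$, there is a classical solution of (\ref{euler}) and (\ref{newton}) on an interval $[0,t_\eps]$, $t_\eps\le c/\eps$, with
\[
|V(0)-V_e|+\|u(0)-u_{V_e}\|_{H^s}\le C_s\eps^{1/2}\ \text{ for every }s,\qquad|\mu(t_\eps)-\mu_e|=\delta .
\]
The initial vorticity $\omega$ is smooth, compactly supported, and has no impulse: $\int x\times\omega=\int|x|^2\omega=0$. In particular $\mu_e$ is Euler unstable.
\end{proposition}

The proof occupies the rest of this section.

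\subsection{An integral to be increased}
The first step is to find a subspace $\cE$ satisfying the hypothesis of Proposition~\ref{profiles}, a smooth first integral $G$ of (\ref{kirchhoff}), and a point $\mu_0=\mu_e+O(\eps^{1/2})$, as follows. Let $\Pi$ be the orthogonal projection to $\cE$. On a fixed neighborhood of $\mu_e$, with constants $C$ and $c_0>0$ independent of $\eps$, it is required that
\begin{equation}\label{G}
\begin{gathered}
|dG|\le C,\qquad|d^2G|\le C\eps^{-1/2},\qquad|dG-\Pi\,dG|\le C|\mu-\mu_e|,\\
|dG(\mu)|\ge2c_0\quad\text{if}\quad G(\mu)\ge G(\mu_0)-\eps^{1/2}.
\end{gathered}
\end{equation}

In case (a) take $\cE=\R J$, $\mu_0=\mu_e$, and $G=\pi\cdot p/|p|$, for which $dG(\mu_e)=\pm J$.

In case (b) each nearby leaf has a nondegenerate minimum of $H$, and these form a surface $\mathcal N$ transverse to the leaves. Let $E$ be $H$ minus its minimum on the leaf. Then $E$ is a smooth first integral, and both $E^{1/2}$ and $|dE|$ are comparable to the distance from $\mathcal N$. The linearization $DX(\mu_e)$ vanishes on $T\mathcal N$. On the tangent space of the leaf it is invertible and preserves a definite form. So $\cE=\operatorname{ann}T_{\mu_e}\mathcal N$ is the sum of the eigenspaces of $\cA$ with nonzero eigenvalues, and $e^{s\cA}$ is bounded.

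The range of $d^2E(\mu_e)$ is $\cE$. Expanding $dE$ about the nearest point of $\mathcal N$ therefore gives $|dE-\Pi\,dE|\le CE^{1/2}|\mu-\mu_e|$. Thus (\ref{G}) holds with $G=(E+\eps)^{1/2}$ and $E(\mu_0)=8\eps$.

\subsection{Placing the vortices}
Fix a large $R$, and take $\mathbf a$ from Proposition~\ref{profiles}. Constants $\Lambda$, $T_0$, $c$, $\delta_1$, $\delta$, and then $\eps$, will be chosen in that order. Below, $C$ may depend on $R$ and $\mathbf a$, but not on these. Put $T=c/\eps$, and assume that $\gamma=\delta_1+\Lambda c$ is small. By Kirchhoff stability, for small $\delta$ the solutions of (\ref{kirchhoff}) that start within $2\delta$ of $\mu_e$ stay within $\delta_1$. Let $\chi$ be a smooth function with $0\le\chi\le1$, equal to $1$ for $|\mu-\mu_e|\le\delta$ and to $0$ for $|\mu-\mu_e|\ge2\delta$.

Let $D$ be the shell $r_0<|x|<R+3+2v_0T$, where $S$ lies in $|x|<r_0$. Let $\mathcal K$ be the set of pairs $(f,w)\in C([0,T];\se^*\times C^2(\bar D))$ such that
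\[
|f(t)|\le\Lambda\eps,\qquad\|w(t)\|_{C^{2,1/2}(D)}\le\Lambda\eps,\qquad\dv w=0 .
\]
This set is closed and convex. A map $(f,w)\mapsto(\tilde f,\tilde w)$ of $\mathcal K$ is defined in three steps.

\subsubsection{The motion of the body}
Solve $\dot\mu=X(\mu)+\chi(\mu)f$ with $\mu(0)=\mu_0$. Outside the ball of radius $2\delta$ this is (\ref{kirchhoff}), so $|\mu-\mu_e|\le\delta_1$ on $[0,T]$. Let $g(t)x=A(t)x+z(t)$ be the rigid motion with body velocity $V=\M^{-1}\mu$ and $g(0)=\mathrm{id}$. Kirchhoff's equations conserve the spatial impulse $Ap$, so here $Ap$ changes by at most $\Lambda c$. Since $p_0\neq0$,
\[
A(t)e_3=e_3+O(\gamma),\qquad\dot z=v_0e_3+O(\gamma).
\]
The path is therefore nearly straight. For integers $1\le j\le T$ put $y_j=g(j)(Re_1)$. Then
\begin{equation}\label{spacing}
|y_j-z(t)|\ge\tfrac12(R+v_0|t-j|),\qquad|y_i-y_j|\ge\tfrac12v_0|i-j|-2R .
\end{equation}

\subsubsection{The vortices}
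At time zero place on the ball $B_j=g(j)B$ the impulse density
\[
a_j(0)=\eps\,g(j)_*\mathbf a(\xi_j),\qquad\xi_j=\Pi\,dG(\mu(j)).
\]
Let $\Phi_t$ be the flow of the spatial velocity $g(t)_*(u_{V(t)}+w(t))$. By (\ref{spacing}), on the ball of radius $2$ about $y_j$ this velocity has $C^{2,1/2}$ norm at most
\begin{equation}\label{velocity}
C'(R+v_0|t-j|)^{-3}+\Lambda\eps ,
\end{equation}
with $C'$ independent of $R$. The time integral of (\ref{velocity}) is $O(R^{-2})+\Lambda c$, which is small. Hence $\Phi_t(B_j)$ stays in that ball, and $\|\Phi_t-\mathrm{id}\|_{C^{2,1/2}(B_j)}\le\frac12$ for $0\le t\le T$.

Transport $a_j$ as a one-form. Since $\Phi_t$ preserves volume,
\[
a_j(t)\circ\Phi_t=(D\Phi_t)^{-t}a_j(0),\qquad(\curl a_j(t))\circ\Phi_t=D\Phi_t\curl a_j(0),
\]
where the superscript $-t$ means inverse transpose. So $a_j(t)$ and $\curl a_j(t)$ both have $C^{1,1/2}$ norm at most $C\eps$. From now on $a_j$ is referred to the body frame, in which its support lies in $D$. The sum $a=\sum_ja_j$ solves (\ref{transport}) with $b=b_V+w$.

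\subsubsection{The new velocity and force}
Put $\tilde w=Pa$, and define $\tilde f$ by the formula (\ref{force}) with $\tilde w$ in place of $w$. Let $y=g(t)^{-1}y_j$. The $C^{2,1/2}$ norm of $Pa_j$ near a point $x\in F$ is at most
\begin{equation}\label{kernel}
C\eps(1+|x-y|)^{-3}.
\end{equation}
Indeed, for the whole space projection $P_0a_j=\curl(-\Delta)^{-1}\curl a_j$, this is the Schauder estimate when $x$ is near $y$. Otherwise it is the decay of the kernel of $\nabla\Delta^{-1}\dv$. The difference $P_0a_j-Pa_j$ is the gradient of a harmonic function whose Neumann data have zero mean and are $O(\eps|y|^{-3})$ with all derivatives. So it is $O(\eps|y|^{-3}(1+|x|)^{-3})$ with all derivatives, which proves (\ref{kernel}).

By (\ref{spacing}) the sum of (\ref{kernel}) over $j$ is at most $C\eps$. By (\ref{spacing}) and the decay of $Y$,
\begin{equation}\label{tail}
\Bigl|\int a_j(t)\cdot Y(V,\xi)\Bigr|\le C\eps(1+|t-j|)^{-3}|\xi| .
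\end{equation}
As $\nabla u_\xi$ is integrable, the quadratic part of $\tilde f$ is at most $C\eps^2$. Hence $|\tilde f|$ and $\|\tilde w\|_{C^{2,1/2}}$ are at most $C\eps$, with $C$ independent of $\Lambda$. Fix $\Lambda$ larger than this constant, so that $\mathcal K$ is mapped to itself.

\subsubsection{The fixed point}
For fixed $\eps$, the fields $a$ and $\curl a$ are bounded in $C^{1,1/2}$ and Lipschitz in $t$ with values in $C^0$, uniformly over $\mathcal K$. By interpolation they are equicontinuous in $t$ with values in $C^{1,1/4}$. So the pairs $(\tilde f,\tilde w)$ are bounded and equicontinuous with values in $\se^*\times C^{2,1/4}(\bar D)$, and form a relatively compact set. The map is continuous, by continuous dependence for ordinary differential equations and the same interpolation. Schauder's theorem gives a fixed point.

Let $t_\eps$ be the first time at which $|\mu-\mu_e|=\delta$, or $T$ if there is none. On $[0,t_\eps]$ one has $\chi=1$, so Proposition~\ref{formulation} gives a classical solution. The field $a(0)$ is a sum of at most $c/\eps$ smooth bumps of size $\eps$, with bounded overlap. So $\|a(0)\|_{H^s}\le C_s\eps^{1/2}$, and $P$ is bounded on $H^s(F)$. Finally $\int a(0)\cdot\zeta_\eta=0$ for all $\eta$, which by integration by parts says that the vorticity has no impulse.

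\subsection{Growth of the integral}
It remains to show that $|\mu-\mu_e|$ reaches $\delta$. Now that $\Lambda$ is fixed, it is absorbed in $C$. For $t\le t_\eps$,
\[
G(\mu(t))-G(\mu_0)=\sum_j\Delta_j+O(\eps^2t),\qquad
\Delta_j=\int_0^t\!\!\int_Fa_j\cdot Y(V,dG(\mu)).
\]
By (\ref{tail}), the indices outside $[T_0,t-T_0]$ contribute at most $C\eps T_0$ in total.

Let $T_0\le j\le t-T_0$. Put $\hat g_s=g(j)^{-1}g(j+s)$ and $\hat\Phi_s=g(j)^{-1}\Phi_{j+s}\,g(j)$. By (\ref{tail}) and a change of variables,
\[
\Delta_j=\eps\int_{-T_0}^{T_0}\!\int_B\mathbf a(\xi_j)\cdot\hat\Phi_s^*(\hat g_s)_*Y(V,dG(\mu))\,dy\,ds+O(\eps T_0^{-2}),
\]
with $V$ and $\mu$ evaluated at time $j+s$. This is to be compared with $\eps\int\mathbf a(\xi_j)\cdot Z_{\xi_j}=\eps|\xi_j|^2$. Write $O_{T_0}$ for a bound whose constant may depend on $T_0$. For $|s|\le T_0$ the following hold.
\begin{enumerate}
\item $V=V_e+O(\delta_1)$, and so $\hat g_s=g_s+O_{T_0}(\delta_1)$.
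\item Since $G$ is a first integral, $\frac d{dt}dG(\mu)=-DX(\mu)^tdG+d^2G\,f$. So by (\ref{G}), $dG(\mu(j+s))=e^{s\cA}\xi_j+O_{T_0}(\delta_1+\eps^{1/2})$.
\item $\|\hat\Phi_s-\Psi_s\|_{C^1(B)}\le C(T_0^{-2}+c)+O_{T_0}(\delta_1+\eps)$. Indeed, by (\ref{velocity}) both maps are within $C(T_0^{-2}+c)$ of the identity at $s=-T_0$. After that their vector fields differ by $O_{T_0}(\delta_1+\eps)$ in $C^1$. The Gronwall factor is bounded independently of $T_0$, because (\ref{velocity}) has bounded integral.
\end{enumerate}
The derivatives of $Y$ are also $O((1+|s|)^{-3})$ on the vortex, so
\[
\bigl|\Delta_j-\eps|\xi_j|^2\bigr|\le\eps\bigl(C(T_0^{-2}+c)+O_{T_0}(\delta_1+\eps^{1/2})\bigr).
\]
Choose $T_0$ large, and then $c$ and $\delta_1$ small, so that the right side is at most $\frac12c_0^2\eps$ for small $\eps$.

As long as $G\ge G(\mu_0)-\eps^{1/2}$, (\ref{G}) gives $|\xi_j|\ge c_0$, provided $\delta_1$ is small. Therefore
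\begin{equation}\label{growth}
G(\mu(t))\ge G(\mu_0)+\tfrac14c_0^2\,\eps t-CT_0\,\eps .
\end{equation}
For small $\eps$ this prevents $G$ from falling to $G(\mu_0)-\eps^{1/2}$, so (\ref{growth}) holds on all of $[0,t_\eps]$. If $t_\eps=T$, then $G$ has increased by at least $\frac18c_0^2c$. But $|dG|\le C$, so $G$ has changed by at most $2C\delta$. Choosing $\delta<c_0^2c/(16C)$ forces $t_\eps<T$. This proves Proposition~\ref{criterion}.

\section{Bodies that radiate}
\subsection{Screw motions}\label{screws}
For $\Omega_0\ne0$ one has $\cR(J,h_{m,\kappa})=-im\pr{\phi_{V_e}}{h_{m,\kappa}}$. So $J$ radiates exactly when
\begin{equation}\label{screw}
\pr{\phi_{V}}{h_{m,\kappa}}\ne0,\qquad\kappa=-m\Omega_0/v_0,
\end{equation}
holds at $V=V_e$ for some $m\ne0$. This condition does not involve $\I$. It makes sense for every $V$ with $\Omega\cdot v\ne0$, steady or not, in a frame adapted to the screw axis of $V$.

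\begin{proposition}\label{rigid}
If $S$ is not a ball, the set of $V$ with $\Omega\cdot v\ne0$ for which (\ref{screw}) fails for all $m\ne0$ lies in a countable union of hypersurfaces.
\end{proposition}

\begin{proof}
The squared modulus of the pairing in (\ref{screw}) does not depend on the adapted frame. It is real analytic on each of the two connected sets $\pm\Omega\cdot v>0$. So it suffices to show that $S$ is a ball if all these pairings vanish identically on one of the two sets. Let $\vec\phi=(\phi_1,\phi_2,\phi_3)$ be the potentials of the unit translations, and put $\hat\phi(k)=\pr{\vec\phi}{e^{k\cdot x}}$.

In any positively oriented frame, take $V=(\Omega_0e_3,e_3)$, divide (\ref{screw}) by $|\kappa|^m$, and let $\Omega_0\to0$. This gives $\pr{\phi_3}{(x_1-ix_2)^m}=0$ for all $m\ge1$, and the same is true for $m=0$. Every null vector is a multiple of $e_1-ie_2$ in some such frame, so
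\[
(\hat\phi(k)\times k)\cdot\bar k=0\qquad\text{for all null }k .
\]
The nonzero null vectors form a connected complex manifold. The function $(\hat\phi(k)\times k)\cdot\bar l$ is holomorphic in $k$, antiholomorphic in $l$, and zero for $k=l$, so it is zero for all null $k$ and $l$. Hence $\hat\phi(k)\times k=0$, and then also $\hat\phi(k)\cdot k=0$. This says that $\curl\vec\phi=0$ and $\dv\vec\phi=0$ near infinity, and so on $F$ by analyticity. Near infinity, $\vec\phi=\nabla N$ with $N$ harmonic and decaying.

The harmonic function $\psi=\phi_V-\zeta_V\cdot\vec\phi$ is linear in $V$ and vanishes for translations, so it depends only on $\Omega$. If $\zeta_V\cdot\nabla h=0$ then $\pr{\zeta_V\cdot\vec\phi}h=-\pr N{\zeta_V\cdot\nabla h}=0$. Fix $\Omega$ parallel to $e_3$, and vary the pitch and the location of the axis. The result is that $\pr\psi{h_{1,\kappa}(\,\cdot-x_0)}=0$ for all $x_0$ and all $\kappa$ of one sign. Differentiating in $x_0$ and using (\ref{h}) gives $\pr\psi{e^{k(\tau)\cdot x}}=0$ for all $\tau$. By analytic continuation in $|\kappa|$ and $\tau$, this holds for all null $k$, so $\psi=0$.

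Therefore $\partial_n(\zeta_V\cdot\vec\phi)=\zeta_V\cdot n$ on $\partial S$ for all $V$. The translations give $(D\vec\phi)n=n$, and then the rotations give $\vec\phi=\sigma n$ for a function $\sigma$ on $\partial S$. Since $D\vec\phi$ is symmetric, the derivative of $\sigma$ along a tangent vector $e$ is $n\cdot(D\vec\phi)e=e\cdot n=0$, and $\sigma$ is constant. Now $0=\dv\vec\phi=1+\sigma\dv_{\partial S}n$, so $\partial S$ has constant mean curvature. A compact connected embedded surface of constant mean curvature is a round sphere, by Alexandrov's theorem~\cite{Alexandrov}.
\end{proof}

Let the body have mass $m_0$, first moment $\mathbf c$, and inertia tensor $\mathbf J$, so that
\[
\I V=(\mathbf J\Omega+\mathbf c\times v,\;m_0v+\Omega\times\mathbf c).
\]
Consider the pairs $(\I,V)$ for which $|\Omega|=1$ and $V$ is steady. In a frame adapted to $V$, steadiness means that the first two components of $p$ and of $\pi$ vanish. These four equations determine $\mathbf c_1$, $\mathbf c_2$, $\mathbf J_{13}$, $\mathbf J_{23}$ from $V$ and the other six parameters. So the pairs form a manifold of dimension $11$, which submerses to the manifold of the $V$.

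The motion is drifting and $J$ radiates, unless $\Omega\cdot v=0$, or $V$ is in the set of Proposition~\ref{rigid}, or $p=0$. When $\Omega\cdot v\ne0$ the last condition determines $m_0$. Thus the exceptional pairs lie in countably many submanifolds of dimension $10$. Apply Sard's theorem to their projections to the ten dimensional space of the $\I$. It follows that \emph{for almost every $\I$ only countably many steady motions with $|\Omega|=1$ are exceptional}.

\subsection{Broadside translation}\label{broadside}
Let $\mathbf M$ be the translational block of $\M$, so that $\mathbf M-m_0$ is the added mass tensor of $S$. Suppose its largest eigenvalue is simple, with eigenvector $e_3$, and write $\mathbf Me_3=M_3e_3$. The \emph{broadside translation} $V_e=(0,v_0e_3)$ is steady, and is a critical point of $H-|p|^2/2M_3$. On the tangent space of the leaf $\delta p\perp e_3$, and always $\delta\mu\cdot\M^{-1}\delta\mu\ge\delta p\cdot\mathbf M^{-1}\delta p$. So the Hessian in (b) is positive definite, and the motion is Kirchhoff stable.

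Replace $\mathbf J$ by $\mathbf J+\ell$, which does not change $\mu_e$, and let $\ell\to\infty$. Then $DX(\mu_e)$ tends to a nilpotent matrix, so the eigenvalues tend to zero. Let $\xi$ be an eigenvector with eigenvalue $\lambda=i\kappa v_0\ne0$. Then $\nu=(\lambda\xi^\Omega,\lambda\xi^v-\xi^\Omega\times v_e)$, and (\ref{adjoint}) gives
\[
\mathbf M\nu^v=p_e\times\xi^\Omega+O(|\nu^\Omega|),\qquad\ell\,\nu_3^\Omega=O(|\nu|).
\]
For large $\ell$ these force $\xi=0$ if $e_3\times\xi^\Omega=0$, so normalize by $|e_3\times\xi^\Omega|=1$. Then $\nu^\Omega\to0$, $\lambda\xi^v$ is bounded, and $\nu^v=\mathbf M^{-1}(p_e\times\xi^\Omega)+o(1)$.

Put $n_\pm=e_1\mp ie_2$ and
\[
h_\pm=2|\kappa|^{-1}h_{\pm1,\kappa}=(n_\pm\cdot x)(1-i\kappa x_3)+O(\kappa^2).
\]
By Green's formula $\pr{\phi_{(0,e)}}{x}=(\mathbf M-m_0+|S|)e$. Substitution gives
\[
\cR(\xi,h_\pm)=n_\pm\cdot(\mathbf M-M_3)\nu^v+o(1).
\]
Since $\mathbf M-M_3$ is invertible on $e_3^\perp$, the map $\xi\mapsto(\cR(\xi,h_+),\cR(\xi,h_-))$ is injective on each eigenspace with $\lambda\ne0$, for large $\ell$.

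The restriction of $\cA$ to $\cE$ is skew for an inner product that depends analytically on $\ell$. By Rellich's theorem \cite[\S II.6]{Kato}, its eigenvalues and eigenprojections have analytic branches on the whole interval where $\I$ is positive definite. Distinct branches cross only on a discrete set. On each branch, the Gram determinant of the map above is analytic and not identically zero. So (b) holds for all but countably many $\ell$. The set of $\I$ for which (b) fails is measurable, so by Fubini's theorem \emph{(b) holds for almost every $\I$}.

\subsection{Ellipsoids}\label{ellipsoids}
Let $S$ be an ellipsoid with distinct semiaxes $a_1,a_2,a_3$ along the coordinate axes, and suppose $\M=\operatorname{diag}(I_1,I_2,I_3,M_1,M_2,M_3)$. For $\{i,j,l\}=\{1,2,3\}$, and with $\Delta(s)^2=\prod_i(a_i^2+s)$, put
\begin{equation}\label{LK}
L_i=\frac{a_1a_2a_3}2\int_0^\infty\frac{ds}{(a_i^2+s)\Delta(s)},\qquad
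L_i'=\frac{a_j^2+a_l^2}{a_j^2-a_l^2}\,(L_l-L_j).
\end{equation}
These extend analytically to all positive semiaxes. For a ball they are $1/3$ and $2/5$, so $L_i\ne L_i'$ outside a closed null set of ellipsoids.

Let $N$ be the decaying solution of $\nabla^2N=1_S$. The classical potentials \cite[Articles 114, 115]{Lamb} are
\[
\phi_\eta=-\zeta_{\Gamma\eta}\cdot\nabla N,\qquad
\Gamma=\operatorname{diag}(\Gamma_1',\Gamma_2',\Gamma_3',\Gamma_1,\Gamma_2,\Gamma_3),
\]
where $\Gamma_i=(1-L_i)^{-1}$ and $\Gamma_i'=(1-L_i')^{-1}$. Also $M_i=m_0+|S|(\Gamma_i-1)$, which is largest for the shortest axis. Hence $\pr{\phi_\eta}h=\int_S\zeta_{\Gamma\eta}\cdot\nabla h$. Moreover
\[
\int_Se^{k\cdot x}=|S|\,\cG(s),\qquad\int_Sx_ie^{k\cdot x}=2|S|a_i^2k_i\,\cG'(s),
\]
where $s=\sum a_i^2k_i^2$ and
\[
\cG(s)=\sum_{l\ge0}\frac{6(l+1)s^l}{(2l+3)!}=1+\frac s{10}+\frac{s^2}{280}+\cdots .
\]
For $k=k(\tau)$ one has $s=\kappa^2(a_1^2\cos^2\tau+a_2^2\sin^2\tau-a_3^2)$.

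\subsubsection{Translations}
The steady translations are along the axes, say $V_e=(0,v_0e_3)$. For $\xi=(\beta e_2,\alpha e_1)$, the eigenvalue problem (\ref{adjoint}) is
\[
I_2\lambda\beta=M_3v_0\alpha,\qquad M_1(\lambda\alpha-\beta v_0)=-M_3v_0\beta,
\]
so that $\beta\ne0$ and $\lambda^2=M_3v_0^2(1-M_3/M_1)/I_2$. There is a similar pair of modes with the indices $1$ and $2$ exchanged. Unless $a_3$ is the shortest axis, there is a real pair of eigenvalues and the motion is not Kirchhoff stable.

If $a_3$ is the shortest, the Hessian is definite by Section~\ref{broadside}. With $\lambda=i\kappa v_0$ and $k=k(\tau)$, substitution gives
\[
\cR(\xi,e^{k\cdot x})=|S|\beta v_0k_1\Bigl((\Gamma_3-\Gamma_1)\frac{M_3}{M_1}\,\cG(s)+2\kappa^2(\Gamma_3-\Gamma_2')(a_1^2-a_3^2)\,\cG'(s)\Bigr).
\]
Here $\Gamma_3\ne\Gamma_1$, the functions $\cG$ and $\cG'$ are linearly independent, and $s$ ranges over an interval as $\tau$ varies. So this amplitude does not vanish identically in $\tau$. It is even in $\tau$, while the amplitudes of the other pair of modes are odd, so there is no cancellation if the two frequencies coincide. By (\ref{h}), every eigenvector with $\lambda\ne0$ radiates, and (b) holds.

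\subsubsection{Screw motions about an axis}
Every $V_e=(\Omega_0e_3,v_0e_3)$ with $v_0>0$ is steady and drifting. For $\Omega_0\ne0$, $m=2$, and $\kappa=-2\Omega_0/v_0$, the pairing in (\ref{screw}) is
\[
-\frac{i\Omega_0|S|}{\pi}\,(\Gamma_3'-\Gamma_3)\int_0^{2\pi}\cG\bigl(\kappa^2(a_1^2\cos^2\tau+a_2^2\sin^2\tau-a_3^2)\bigr)\cos2\tau\,d\tau .
\]
The integral is an entire function of $\kappa$, whose $\kappa^2$ coefficient is a nonzero multiple of $a_1^2-a_2^2$. So its zeros are isolated. If $a_3$ is the shortest axis, it has no real zero except $\kappa=0$, because $\cG$ is strictly increasing on $[0,\infty)$ and its argument is then a positive, strictly monotone function of $\cos2\tau$. Thus $J$ radiates away from these zeros, provided $L_3\ne L_3'$.

\section*{Summary}
A steady motion that is not Kirchhoff stable is Euler unstable, and Proposition~\ref{criterion} applies to the others. So Sections~\ref{screws} and~\ref{broadside} establish Theorem~\ref{general}, and Section~\ref{ellipsoids} establishes Theorem~\ref{ellipsoid}.

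\begin{theorem}\label{general}
Let $S$ be any body with smooth connected boundary, other than a ball. For almost every distribution of mass:
\begin{enumerate}
\item all steady motions with $\Omega\ne0$ are Euler unstable, apart from the scalar multiples of at most countably many;
\item if the largest eigenvalue of the added mass tensor is simple, then broadside translation, at any nonzero speed, is Euler unstable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ellipsoid}
Let $S$ be an ellipsoid with three distinct axes, and let the distribution of mass be any for which $\M$ is diagonal along those axes.
\begin{enumerate}
\item Every steady translation with nonzero speed is Euler unstable.
\item Suppose the constants (\ref{LK}) satisfy $L_i\ne L_i'$. Then the screw motions $(\Omega_0e_i,v_0e_i)$ with $v_0\ne0$ are Euler unstable, except possibly for a discrete set of ratios $\Omega_0/v_0$. If $a_i$ is the shortest axis there are no exceptions.
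\end{enumerate}
\end{theorem}

The motions covered include broadside translation and, with the stated exceptions, the two parameter family of Kirchhoff stable motions near it. For the Kirchhoff stable motions covered, a perturbation of size $\eta$ in $H^s$ produces a fixed change in the velocity of the body within time $O(\eta^{-2})$.

The result has three limitations. The perturbing vorticity is small in $W^{s,r}$ for every $s$ and every $r>1$, but it is not small in $L^1$. The change $\delta$ is fixed but may be small, since the vortices are followed only for a fraction of their turnover time. And motions without drift are not covered: under the hypothesis of Theorem~\ref{ellipsoid}(2), the KAM stable pure rotations of \cite{Patrick} are limits of Euler unstable steady motions, but whether they are themselves Euler unstable remains open.

\end{document}
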